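\documentclass[11pt]{amsart}
\usepackage{amsfonts,amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{definition}[equation]{Definition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{theorem}[equation]{Theorem}
\numberwithin{equation}{subsection}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\wX}{\widetilde{X}}
\newcommand{\wZ}{\widetilde{Z}}
\newcommand{\gM}{\mathfrak{M}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\gr}{gr}

\begin{document}
\title{Zeroth Poisson and Hochschild homology of quiver varieties of ADE type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

In this paper we prove the Etingof--Schedler conjecture for Nakajima
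quiver varieties of ADE type. These are the moduli spaces of framed
modules over the preprojective algebras of ADE quivers. We show that
the zeroth Poisson homology of such a variety $X$ has the dimension of
the top cohomology of its symplectic resolution, which is a weight
multiplicity of the corresponding simple Lie algebra. It follows that
the Poisson--de Rham homology of $X$ is the cohomology of the
resolution. We also find the dimension of the zeroth Hochschild homology
of the quantizations of $X$ for all values of the parameter.

The Hochschild homology of the preprojective algebra itself was computed
by Etingof and Eu \cite{EE} in terms of the exponents $m_i$ of the root
system. The exponents also describe the simplest quiver variety, the
Kleinian singularity, whose zeroth Poisson homology is its Jacobi ring
\cite{AL}, with Hilbert series $\sum t^{2m_i-2}$. The conjecture, stated
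in \cite{ES3}, is the expected extension of this fact to varieties with
a symplectic resolution. It is known for symmetric powers of Kleinian
singularities \cite{ES2}, \cite{ES3}, for Slodowy slices in nilpotent
cones \cite{ES4}, and for hypertoric varieties \cite{P}, \cite{PS}; see
the survey \cite{ES5}. To our knowledge it was open for ADE quiver
varieties in general, already in type $A$.

The difficulty is to bound the number of Poisson traces from above.
Our method is to deduce the bound at a singular point from a bound on
an ambient variety. Namely, we show that an affine variety which has no
more Poisson traces than predicted also has no more than predicted at
each of its points. For this we compare the $D$-module of \cite{ES1}
with the direct image from the resolution in a one-parameter family, a
comparison that goes back to \cite{PS}. Then we exhibit every ADE quiver
variety as a singularity of a Calogero--Moser space. That space is a
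deformation of a symmetric power of a Kleinian singularity, so the
required global bound follows from \cite{ES2}. The singularities of
Calogero--Moser spaces are studied systematically in \cite{BMS}; we need
only one explicit point, which we construct directly.

The same method works for traces twisted by an exponential. In this way
we show that the numerical form of Hikita's conjecture \cite{H} implies
the Etingof--Schedler conjecture in degree zero. This gives the latter
for the ADE slices in affine Grassmannians which are resolved by
convolution.

We note that we compute dimensions only. The Hilbert series of the
zeroth Poisson homology is the subject of a conjecture of Proudfoot
\cite{P}, which we do not prove.

\section{Preliminaries}

\subsection{Root system parameters}\label{roots}
We work over $\C$. Let $Q$ be a quiver of ADE type with vertex set $I$,
$|I|=r$. Let $\Phi$ be its root system, $\alpha_i$ the simple roots and
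$\varpi_i$ the fundamental weights. We identify the root lattice with
$\Z^I$ and normalize the form by $(\alpha_i,\alpha_i)=2$. For
$v,w\in\Z_+^I$ we put
\[
\lambda=\sum w_i\varpi_i,\qquad \mu=\lambda-v,\qquad
n=\frac{(\lambda,\lambda)-(\mu,\mu)}2=(\mu,v)+\frac{(v,v)}2 .
\]
We always assume that $\mu$ is dominant. Let $V_\lambda[\mu]$ be the
weight space of weight $\mu$ in the irreducible representation
$V_\lambda$ of the simple Lie algebra attached to $Q$.

\subsection{Deformed preprojective algebras}\label{dpa}
Let $P$ be any quiver without loops, with vertex set $J$. The lattice
$\Z^J$ carries the symmetric Cartan form $(-,-)$. We write
$q(\alpha)=(\alpha,\alpha)/2$. Every root satisfies $q(\alpha)\le1$,
with equality for real roots. For $\zeta\in\C^J$, the \emph{deformed
preprojective algebra} $\Pi^\zeta(P)$ is the path algebra of the double
of $P$ modulo the relation $\sum_{a\in P}[a,a^*]=\sum\zeta_je_j$.
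We use the following special case of \cite[Theorem 1.2]{CB1}.

\begin{proposition}\label{simple}
Let $\alpha$ be a positive root with $\zeta\cdot\alpha=0$. Suppose that
$\alpha$ is not a sum of two or more positive roots annihilated by
$\zeta$. Then $\Pi^\zeta(P)$ has a simple module of dimension vector
$\alpha$.
\end{proposition}

\subsection{Symplectic resolutions}\label{sr}
Let $X$ be a normal affine Poisson variety of dimension $2n$. A
\emph{symplectic resolution} is a projective birational Poisson morphism
$\pi:\wX\to X$ with $\wX$ smooth and symplectic. Such a morphism is
semismall \cite{Ka}.

We call $\pi$ \emph{conical} if it is equivariant for an action of
$\C^\times$ which contracts $X$ to a point $0$ and under which the
symplectic form has positive degree. In that case
$H^*(\wX)=H^*(\pi^{-1}(0))$, and the odd cohomology vanishes
\cite[Section 2]{BPW}.

\begin{definition}
A \emph{smoothing} of $\pi$ consists of a Zariski neighborhood $S$ of
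$0\in\mathbb A^1$, a flat affine Poisson $S$-scheme $\cX$ of finite
type, a smooth $S$-scheme $\widetilde{\cX}$ with a fiberwise symplectic
form, and a projective Poisson $S$-morphism $\widetilde{\cX}\to\cX$
which is $\pi$ over $0$ and an isomorphism over $S\setminus0$.
\end{definition}

Every conical symplectic resolution has a smoothing, namely a generic
line in its universal deformation; see \cite[Section 2]{BPW}.

\subsection{Quiver varieties}\label{qv}
Let $P$ be as in \ref{dpa}, $v,w\in\Z_+^J$ and $\zeta\in\C^J$. Let $P^w$
be obtained from $P$ by adding a vertex $\infty$ and $w_j$ arrows from
$\infty$ to $j$. We extend $\zeta$ by $\zeta_\infty=-\zeta\cdot v$.
Consider $\Pi^\zeta(P^w)$-modules of dimension vector $\alpha_\infty+v$.
Let $\gM^0_\zeta(v,w)$ be the affine Poisson variety of semisimple
modules, and $\gM_\zeta(v,w)$ the smooth symplectic variety of modules
generated at the vertex $\infty$. Semisimplification is a projective
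morphism $\pi:\gM_\zeta(v,w)\to\gM^0_\zeta(v,w)$. Up to isomorphism,
these do not depend on the orientation of $P$.

We recall three standard facts.

\smallskip
{\bf (Q1)} (\cite{N1}, \cite[Section 10]{N2}, \cite{CB1}, \cite{CB2}.)
For $P=Q$ and $\mu$ dominant, put $X(v,w)=\gM_0^0(v,w)$. Then $\pi$ is a
conical symplectic resolution of $X(v,w)$, of dimension $2n$, and
\[
\dim H^{2n}(\pi^{-1}(0))=\dim V_\lambda[\mu].
\]
The transversal slices to the symplectic leaves of $X(v,w)$ are again
varieties $X(v',w')$, with the same $\mu$. The moment map defining
$X(v,w)$ is flat, and its zero fiber is reduced.

\smallskip
{\bf (Q2)} (\cite[Section 6]{N1}, \cite[Section 4]{CB2}; for the Poisson
structure see \cite[Section 2.1]{BL}, \cite[Section 3]{BS}.)
Let $x\in\gM^0_\zeta(v,w)$ be a module $E\oplus\bigoplus_iS_i^{\oplus
u_i}$, where $E$ and the $S_i$ are pairwise nonisomorphic simple modules
and $\dim E_\infty=1$. Suppose that their dimension vectors $\beta$ and
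$\gamma_i$ are real roots. Let $P'$ be a quiver with
$-(\gamma_i,\gamma_j)$ edges between $i\ne j$, and put
$w_i'=-(\beta,\gamma_i)$. Then the formal neighborhood of $x$ is
isomorphic, as a Poisson scheme, to the formal neighborhood of $0$ in
the variety $\gM^0_0(u,w')$ of $P'$. The fibers of $\pi$ over these two
points are isomorphic.

\smallskip
{\bf (Q3)} (\cite{N1}, \cite{EG}, \cite{GG}, \cite{Ku}.)
Let $\widehat Q$ be the affine quiver of $Q$, with extending vertex $0$
and minimal imaginary root $\delta$. Let $\Gamma\subset SL_2(\C)$ be the
corresponding finite group. For $P=\widehat Q$ and $w$ the unit vector
at the vertex $0$, put
\[
Z_\zeta=\gM^0_\zeta(n\delta,w),\qquad \wZ_\zeta=\gM_\zeta(n\delta,w).
\]
The $Z_\zeta$ are the \emph{Calogero--Moser spaces}. They form a flat
family, $Z_0=S^n(\C^2/\Gamma)$, and $\gr\cO(Z_\zeta)=\cO(Z_0)$ as
Poisson algebras, for the filtration by length of paths. The morphisms
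$\wZ_\zeta\to Z_\zeta$ are symplectic resolutions and form a
simultaneous resolution of the family. They are isomorphisms for $\zeta$
outside a finite union of root hyperplanes. In particular, the line
$\zeta+t(1,\dots,1)$ gives a smoothing of $\wZ_\zeta\to Z_\zeta$.
Every $\wZ_\zeta$ is diffeomorphic to the Hilbert scheme of $n$ points
on the minimal resolution of $\C^2/\Gamma$.

\subsection{Poisson traces}
Let $X$ be an affine Poisson variety. Its \emph{zeroth Poisson homology}
is
\[
HP_0(X)=\cO(X)/\{\cO(X),\cO(X)\},
\]
and the elements of the dual space are called \emph{Poisson traces}.
More generally, for $h\in\cO(X)$ we define
\[
HP_0(X,h)=\cO(X)\big/\operatorname{span}\big(\{f,g\}+g\{f,h\}:\
f,g\in\cO(X)\big).
\]

For $x\in X$, let $\Tr_x(X)$ be the space of Poisson traces which vanish
on some power of the maximal ideal of $x$. It depends only on the formal
neighborhood of $x$ as a Poisson scheme. If $X$ is conical, then
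$\Tr_0(X)$ is the graded dual of $HP_0(X)$.

Define integers $a_n$ by $\sum a_nz^n=\prod_{k\ge1}(1-z^k)^{-r}$. The
main theorem of \cite{ES2} gives
\begin{equation}\label{sym}
\dim HP_0(S^n(\C^2/\Gamma))=a_n .
\end{equation}
By (Q3) and G\"ottsche's formula \cite{GS}, we also have
\begin{equation}\label{hilb}
\dim H^{2n}(\wZ_\zeta)=a_n,\qquad H^{2n-1}(\wZ_\zeta)=0 .
\end{equation}

\subsection{The $D$-module $M(X)$}\label{dmod}
Embed $X$ as a closed subvariety of an affine space $U$, and let $D$ be
the algebra of differential operators on $U$. All $D$-modules will be
right modules. Following \cite{ES1}, let $M(X)$ be the quotient of $D$
by the right ideal generated by the ideal of $X$ and by lifts to $U$ of
the Hamiltonian vector fields of $X$. If $X$ is smooth and symplectic,
the Liouville volume form identifies $M(X)$ with the direct image of the
canonical sheaf $\omega_X$.

Let $h\in\cO(X)$, and fix a lift of $h$ to $U$. For a $D$-module $M$ put
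\[
H_i(M,h)=\Tor_i^D(M,\cO(U)e^h).
\]
The groups $HP_i^{DR}(X)=H_i(M(X),0)$ are the \emph{Poisson--de Rham
homology} of $X$. Let $\Delta_x$ be the simple $D$-module of
distributions supported at $x$. Directly from the definitions,
\begin{equation}\label{basic}
\begin{gathered}
H_0(M(X),h)=HP_0(X,h),\qquad H_0(\Delta_x,h)=\C,\\
\Hom_D(M(X),\Delta_x)=\Tr_x(X).
\end{gathered}
\end{equation}

Let $\pi:\wX\to X$ be a symplectic resolution, and let
$\pi_*\omega_{\wX}$ be the $D$-module direct image to $U$. Since $\pi$
is semismall, the decomposition theorem shows that $\pi_*\omega_{\wX}$
is a semisimple holonomic module concentrated in degree zero, and that
it contains $\Delta_x$ with multiplicity $\dim H^{2n}(\pi^{-1}(x))$.
Moreover,
\begin{equation}\label{push}
H_i(\pi_*\omega_{\wX},h)=H_h^{2n-i}(\wX),
\end{equation}
where $H_h^*(\wX)$ is the hypercohomology of the algebraic de Rham
complex with differential $d+dh\wedge$.

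The \emph{Etingof--Schedler conjecture} \cite{ES3} consists of the
following statements, each of which implies the previous one:
\begin{itemize}
\item[(a)] $HP_0(X)\cong H^{2n}(\wX)$;
\item[(b)] $HP_i^{DR}(X)\cong H^{2n-i}(\wX)$ for all $i$;
\item[(c)] $M(X)\cong\pi_*\omega_{\wX}$.
\end{itemize}
We will use the following theorem of Proudfoot and Schedler
\cite[Theorem 4.1]{PS}.

\begin{theorem}\label{ps}
Let $\pi:\wX\to X$ be a conical symplectic resolution. Suppose that the
transversal slice to every symplectic leaf of $X$ is conical and
satisfies {\rm (a)}. Then {\rm (c)} holds for $X$.
\end{theorem}

\section{The main results}

Let $Q$, $v$, $w$, $\lambda$, $\mu$, $n$ be as in \ref{roots}. We have
the following theorems.

\begin{theorem}\label{t1}
The zeroth Poisson homology of the quiver variety $X(v,w)$ has dimension
\[
\dim HP_0(X(v,w))=\dim V_\lambda[\mu].
\]
\end{theorem}

\begin{theorem}\label{t2}
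All three parts of the Etingof--Schedler conjecture hold for $X=X(v,w)$
and $\wX=\gM_0(v,w)$. That is,
\[
M(X)\cong\pi_*\omega_{\wX},\qquad
HP_i^{DR}(X)\cong H^{2n-i}(\wX)\quad\text{for all }i.
\]
\end{theorem}

(The assumption that $\mu$ is dominant loses nothing: for other $\mu$,
the reflection isomorphisms \cite{Ma} identify the affinization of a
nonempty $\gM_0(v,w)$ with one of the varieties above.)

For the next result, let $\pi:\wX\to X$ be any conical symplectic
resolution. Suppose that it carries a Hamiltonian action of
$T=\C^\times$ which commutes with the conical action and has finitely
many fixed points on $\wX$. Let $X^T$ be the fixed point \emph{scheme}.
Hikita's conjecture \cite{H} identifies $\cO(X^T)$ with the cohomology
ring of the symplectic dual resolution, whose dimension is expected to
be $|\wX^T|$.

\begin{theorem}\label{t3}
If $\dim\cO(X^T)\le|\wX^T|$, then $\dim HP_0(X)=\dim H^{\dim X}(\wX)$.
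\end{theorem}

\begin{corollary}\label{slices}
Let $\lambda=\varpi_{i_1}+\dots+\varpi_{i_N}$ be a sum of minuscule
weights. Let $X$ be the transversal slice to ${\rm Gr}^\mu$ in
$\overline{{\rm Gr}^\lambda}$, in the affine Grassmannian of the adjoint
group of type $Q$. Then $\dim HP_0(X)$ is the multiplicity of $V_\mu$ in
$V_{\varpi_{i_1}}\otimes\dots\otimes V_{\varpi_{i_N}}$.
\end{corollary}

These results are proved in Section \ref{proofs}. The consequences of
Theorem \ref{t1} for Hochschild homology are given in Section
\ref{quant}.

\section{Poisson traces and symplectic resolutions}\label{proofs}

\subsection{A quotient of $M(X)$}
In this subsection and the next, $\pi:\wX\to X$ is a symplectic
resolution of dimension $2n$ which has a smoothing. It need not be
conical. The following lemma is a form of the nearby cycle argument of
\cite{PS}.

\begin{lemma}\label{quot}
The module $M(X)$ has a quotient $M'$ of finite length which has the
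same composition factors as $\pi_*\omega_{\wX}$, with the same
multiplicities.
\end{lemma}

\begin{proof}
Let $t$ be the coordinate on $S$. We may assume that $S$ is affine and
that $\cX$ is a closed subscheme of $U\times S$. Put
$D_S=D\otimes\cO(S)$. We compare two finitely generated $D_S$-modules.

The first is the quotient $\mathcal M$ of $D_S$ by the right ideal
generated by the ideal of $\cX$ and by lifts of the Hamiltonian vector
fields of $\cX$, which are tangent to the fibers over $S$. Clearly
$\mathcal M/t\mathcal M=M(X)$.

The second comes from the relative direct image
\[
\mathcal N^\bullet=R\Gamma\big(\widetilde{\cX},\
\Omega^{2n+\bullet}_{\widetilde{\cX}/S}\otimes_{\cO(U)}D\big).
\]
The morphism $\widetilde{\cX}\to U\times S$ is projective, so the groups
$H^b(\widetilde{\cX},\Omega^a_{\widetilde{\cX}/S})$ are finitely
generated over $\cO(U\times S)$. Hence each $H^j=H^j(\mathcal
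N^\bullet)$ is finitely generated over $D_S$. A \v{C}ech complex for
$\mathcal N^\bullet$ is flat over $\cO(S)$, and modulo $t$ it computes
$\pi_*\omega_{\wX}$. So there are exact sequences
\begin{equation}\label{uct}
0\to H^j/tH^j\to H^j(\pi_*\omega_{\wX})\to
\ker(t:H^{j+1}\to H^{j+1})\to0 .
\end{equation}
The middle term is zero for $j\ne0$.

Over $S\setminus0$ the morphism $\widetilde{\cX}\to U\times S$ is a
closed embedding of a family of smooth symplectic varieties. Therefore
$H^j[t^{-1}]=0$ for $j\ne0$, and the Liouville form gives an isomorphism
$H^0[t^{-1}]\cong\mathcal M[t^{-1}]$. For $j\ne0$ the module $H^j$ is
thus killed by a power of $t$. It also satisfies $H^j=tH^j$, by
\eqref{uct}, so $H^j=0$. Now \eqref{uct} with $j=-1$ and $j=0$ shows
that $\mathcal N=H^0$ has no $t$-torsion and that
$\mathcal N/t\mathcal N=\pi_*\omega_{\wX}$.

Let $\mathcal M'$ be the image of $\mathcal M$ in $\mathcal M[t^{-1}]$,
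and put $M'=\mathcal M'/t\mathcal M'$. This is a quotient of $M(X)$.
Both $\mathcal M'$ and $\mathcal N$ are finitely generated
$D_S$-submodules of $\mathcal M[t^{-1}]$ which span it over
$\C[t^{\pm1}]$. It remains to show that two such lattices $L$, $L'$ have
reductions modulo $t$ with the same composition factors.

The lattices $L+t^kL'$ are equal to $L$ for $k\gg0$ and to $t^kL'$ for
$k\ll0$. Passing through them one at a time, we reduce to the case
$tL\subset L'\subset L$. Then the claim follows from the exact sequences
\begin{gather*}
0\to L'/tL\to L/tL\to L/L'\to0,\\
0\to L/L'\stackrel{t}{\to}L'/tL'\to L'/tL\to0.
\end{gather*}
\end{proof}

\subsection{From global traces to local traces}

\begin{proposition}\label{key}
Let $h\in\cO(X)$, and suppose that $H_h^{2n-1}(\wX)=0$. Then
\begin{equation}\label{lower}
\dim HP_0(X,h)\ge\dim H_h^{2n}(\wX).
\end{equation}
If equality holds, then for every point $x\in X$
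\[
\dim\Tr_x(X)\le\dim H^{2n}(\pi^{-1}(x)).
\]
\end{proposition}

\begin{proof}
Lemma \ref{quot} gives an exact sequence
\[
0\to K\to M(X)\to M'\to0 .
\]
Since $\pi_*\omega_{\wX}$ is semisimple, every composition factor $L$ of
$M'$ is a direct summand of it. By \eqref{push} and our assumption,
$H_1(L,h)=0$. Induction along a composition series shows that
$H_1(M',h)=0$ and that
\[
\dim H_0(M',h)=\sum_L\dim H_0(L,h)=\dim H_h^{2n}(\wX),
\]
where the factors are counted with multiplicity. By \eqref{basic} we
obtain an exact sequence
\[
0\to H_0(K,h)\to HP_0(X,h)\to H_0(M',h)\to0 .
\]
This proves \eqref{lower}, and shows that equality holds only if
$H_0(K,h)=0$.

Suppose that $H_0(K,h)=0$. A nonzero homomorphism $K\to\Delta_x$ would
be surjective, because $\Delta_x$ is simple. It would then induce a
surjection from $H_0(K,h)$ onto $H_0(\Delta_x,h)=\C$, which is
impossible. So every homomorphism $M(X)\to\Delta_x$ vanishes on $K$, and
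\[
\Tr_x(X)=\Hom_D(M(X),\Delta_x)=\Hom_D(M',\Delta_x).
\]
The dimension of the last space is at most the multiplicity of
$\Delta_x$ in $M'$. This multiplicity is the same as in
$\pi_*\omega_{\wX}$, so it equals $\dim H^{2n}(\pi^{-1}(x))$.
\end{proof}

\begin{corollary}\label{cone}
Let $\pi$ be conical. Then $\dim HP_0(X)\ge\dim H^{2n}(\pi^{-1}(0))$.
\end{corollary}

\begin{proof}
Take $h=0$ in \eqref{lower}, and use the facts recalled in \ref{sr}.
\end{proof}

\begin{corollary}\label{cm}
For every $\zeta$ and every point $x$ of the Calogero--Moser space
$Z_\zeta$, one has $\dim\Tr_x(Z_\zeta)\le\dim H^{2n}(\pi^{-1}(x))$.
\end{corollary}

\begin{proof}
Since $\gr\cO(Z_\zeta)=\cO(Z_0)$ as Poisson algebras, $HP_0(Z_0)$
surjects onto $\gr HP_0(Z_\zeta)$. By \eqref{sym} and \eqref{hilb},
\[
\dim HP_0(Z_\zeta)\le a_n=\dim H^{2n}(\wZ_\zeta),\qquad
H^{2n-1}(\wZ_\zeta)=0 .
\]
So Proposition \ref{key} applies with $h=0$, and equality holds in
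\eqref{lower}.
\end{proof}

\subsection{Quiver varieties inside Calogero--Moser spaces}
We return to the notation of \ref{roots}, and assume $v\ne0$, so that
$n\ge1$. Define a parameter $\zeta$ for $\widehat Q$ by
\[
\zeta\cdot\delta=1,\qquad \zeta_i=-(\mu,\alpha_i)\quad(i\in I).
\]

\begin{proposition}\label{embed}
There is a point $x\in Z_\zeta$ whose formal neighborhood is isomorphic,
as a Poisson scheme, to that of $0$ in $X(v,w)$. The fibers of the
resolutions over these two points are isomorphic.
\end{proposition}

\begin{proof}
The framed quiver defining $Z_\zeta$ is $\widehat Q$ with a vertex
$\infty$ joined to $0$ by one edge. Its root lattice is
$\Z\alpha_\infty\oplus\Z\delta\oplus\Z^I$. For $c,c'\in\Z$ and
$u,u'\in\Z^I$ we have
\begin{gather*}
(c\delta+u,c'\delta+u')=(u,u'),\qquad(\alpha_\infty,c\delta+u)=-c,\\
\zeta\cdot(c\delta+u)=c-(\mu,u).
\end{gather*}
We construct the simple summands of $x$ in two steps.

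\underline{The modules $S_i$}:

The roots with zero coefficient at $\infty$ are the roots of
$\widehat Q$. Those annihilated by $\zeta$ are $u+(\mu,u)\delta$ with
$u\in\Phi$. Since $\mu$ is dominant, such a root is positive exactly
when $u$ is positive. Put
\[
\gamma_i=\alpha_i+(\mu,\alpha_i)\delta\qquad(i\in I).
\]
These are linearly independent real roots, and every positive root of
$\widehat Q$ annihilated by $\zeta$ is a nonnegative integer combination
of them. By Proposition \ref{simple} there is a simple module $S_i$ of
dimension vector $\gamma_i$. Note that
$(\gamma_i,\gamma_j)=(\alpha_i,\alpha_j)$.

\underline{The module $E$}:

For $u\in\Z^I$ put $b(u)=\alpha_\infty+\frac{(u,u)}2\delta-u$. We claim
that $b(u)$ is a real root. This is clear for $u=0$. For $\epsilon=\pm1$
and $k=\epsilon-(u,\alpha_i)$, we have
$(b(u),k\delta+\alpha_i)=-\epsilon$. So the reflection in the real root
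$k\delta+\alpha_i$ sends $b(u)$ to
\[
b(u)+\epsilon(k\delta+\alpha_i)=b(u-\epsilon\alpha_i).
\]
This proves the claim. The root $b(u)$ is positive, because its
coefficient at $\infty$ is $1$.

Let $\beta=b(v)$. From $n=(\mu,v)+(v,v)/2$ we get
\begin{equation}\label{sum}
\beta+\sum_iv_i\gamma_i=\alpha_\infty+n\delta .
\end{equation}
By our convention on $\zeta_\infty$, the right hand side is annihilated
by $\zeta$. Hence $\zeta\cdot\beta=0$. Moreover,
\begin{equation}\label{framing}
(\beta,\gamma_i)=-(\mu,\alpha_i)-(v,\alpha_i)=-(\lambda,\alpha_i)=-w_i .
\end{equation}

Suppose that $\beta$ is a sum of two or more positive roots annihilated
by $\zeta$. Exactly one of them, say $\beta'$, has nonzero coefficient
at $\infty$. The others add up to $\sum u_i\gamma_i$ for some nonzero
$u\in\Z_+^I$. By \eqref{framing},
\[
q(\beta')=q\Big(\beta-\sum u_i\gamma_i\Big)
=1+\sum u_iw_i+\frac{(u,u)}2>1,
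\]
so $\beta'$ is not a root. This contradiction and Proposition
\ref{simple} give a simple module $E$ of dimension vector $\beta$.

By \eqref{sum}, the module $x=E\oplus\bigoplus_iS_i^{\oplus v_i}$ is a
point of $Z_\zeta$. In (Q2) we may take $P'=Q$, since
$(\gamma_i,\gamma_j)=(\alpha_i,\alpha_j)$, and we have $w'=w$ by
\eqref{framing}. The proposition follows.
\end{proof}

Now let $X=X(v,w)$. If $v=0$, then $X$ is a point and Theorem \ref{t1}
is trivial. Otherwise, Proposition \ref{embed}, Corollary \ref{cm} and
(Q1) give
\[
\dim HP_0(X)=\dim\Tr_0(X)=\dim\Tr_x(Z_\zeta)
\le\dim H^{2n}(\pi^{-1}(x))=\dim V_\lambda[\mu].
\]
The opposite inequality is Corollary \ref{cone}. This proves Theorem
\ref{t1}.

By (Q1), every transversal slice of $X$ is a quiver variety to which
Theorem \ref{t1} applies. Therefore Theorem \ref{t2} follows from
Theorem \ref{ps}.

\subsection{Twisting by a moment map}
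We now turn to Theorem \ref{t3}. Let $\dim X=2n>0$, and let $h$ be the
moment map of $T$ with $h(0)=0$. The two actions commute, so $h$ is
homogeneous of positive degree for the conical action.

\begin{lemma}\label{morse}
One has $H^j_h(\wX)=0$ for $j\ne2n$, and $\dim H_h^{2n}(\wX)=|\wX^T|$.
\end{lemma}

\begin{proof}
By homogeneity, $h:\wX\to\C$ is a locally trivial fibration over
$\C^\times$. The comparison theorem for twisted de Rham cohomology
\cite{Sa} therefore gives
\[
H^j_h(\wX)\cong H^j(\wX,h^{-1}(1);\C).
\]
The conical action identifies this pair, up to homotopy, with the
preimage under $\pi$ of a Milnor ball and a Milnor fiber of $h$ at
$0\in X$. So the right hand side is the stalk at $0$ of the vanishing
cycles of $R\pi_*\C$. Since $\pi$ is proper, this is the cohomology of
$\pi^{-1}(0)$ with coefficients in the vanishing cycles of $h$ on $\wX$.

The critical points of $h$ on $\wX$ are the fixed points of $T$. They
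are nondegenerate, because all tangent weights at an isolated fixed
point are nonzero. They lie in $\pi^{-1}(0)$, because the conical action
preserves the finite set $\wX^T$ and hence fixes it pointwise. Each of
them contributes one dimension to $H^{2n}(\wX,h^{-1}(1);\C)$ and nothing
in other degrees.
\end{proof}

\begin{lemma}\label{balg}
One has $\dim HP_0(X,h)\le\dim\cO(X^T)$.
\end{lemma}

\begin{proof}
If $f$ has $T$-weight $k$, then $\{h,f\}=\pm kf$. So the ideal of $X^T$
is spanned by the elements $g\{f,h\}$ with $f,g$ homogeneous for the
conical grading. Since $h$ has positive degree, a nonzero element of
this form is the top degree term of $\{f,g\}+g\{f,h\}$. Thus $\cO(X^T)$
surjects onto $\gr HP_0(X,h)$ for the filtration by degree.
\end{proof}

Under the assumption of Theorem \ref{t3}, these lemmas show that
Proposition \ref{key} applies to $h$ and that equality holds in
\eqref{lower}. Taking $x=0$ we get
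\[
\dim HP_0(X)=\dim\Tr_0(X)\le\dim H^{2n}(\pi^{-1}(0))=\dim H^{2n}(\wX).
\]
Together with Corollary \ref{cone}, this proves Theorem \ref{t3}.

\begin{proof}[Proof of Corollary \ref{slices}]
Put $V=V_{\varpi_{i_1}}\otimes\dots\otimes V_{\varpi_{i_N}}$. By
\cite[Section 2]{KWWY}, the convolution morphism restricts to a conical
symplectic resolution $\wX\to X$. Let $T$ act through a regular
cocharacter of the maximal torus. Its fixed points on $\wX$ correspond
to sequences $(\nu_1,\dots,\nu_N)$ with sum $\mu$, where $\nu_a$ is a
weight of $V_{\varpi_{i_a}}$. So $|\wX^T|=\dim V[\mu]$.

Hikita's conjecture for $X$ is proved in \cite[Section 8]{KTWWY}: there
is an isomorphism $\cO(X^T)\cong H^*(\gM_0(v,w))$. The variety
$\gM_0(v,w)$ has no odd cohomology. Since the $\varpi_{i_a}$ are
minuscule, the maximal torus of $\prod GL(w_i)$ acts on it with
$\dim V[\mu]$ fixed points. Hence $\dim\cO(X^T)=\dim V[\mu]$, and
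Theorem \ref{t3} applies. By the geometric Satake correspondence,
$\dim H^{\dim X}(\wX)$ is the multiplicity of $V_\mu$ in $V$.
\end{proof}

\section{The deformed and quantized quiver varieties}\label{quant}

Let $X=X(v,w)$, and let $B=\C[\zeta_i\ (i\in I),\hbar]$. Let
$\mathcal A$ be the graded $B$-algebra obtained by quantum Hamiltonian
reduction of the homogenized Weyl algebra of the framed double quiver;
see \cite[Section 2]{BL}. By the last assertion of (Q1), $\mathcal A$ is
a free $B$-module, and its fiber at $(\zeta,0)$ is
$\cO(\gM^0_\zeta(v,w))$. Its fiber $A_\zeta$ at $(\zeta,1)$ is a
filtered algebra with $\gr A_\zeta=\cO(X)$, the \emph{quantized quiver
variety}.

\begin{theorem}\label{t4}
For every $\zeta\in\C^I$,
\[
\dim HH_0(A_\zeta)=\dim HP_0(\gM_\zeta^0(v,w))=\dim V_\lambda[\mu].
\]
The natural surjection $HP_0(X)\to\gr HH_0(A_\zeta)$ is an isomorphism.
\end{theorem}

\begin{proof}
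Put $m=\dim V_\lambda[\mu]$. Let $\mathcal H$ be the quotient of
$\mathcal A$ by the span of the elements $\hbar^{-1}[a,b]$. It is a
nonnegatively graded $B$-module. Its fibers at $(\zeta,0)$ and
$(\zeta,1)$ are $HP_0(\gM^0_\zeta(v,w))$ and $HH_0(A_\zeta)$. By Theorem
\ref{t1} and the graded Nakayama lemma, $\mathcal H$ is generated by $m$
elements. It suffices to show that its rank is at least $m$, since
$\mathcal H$ is then free of rank $m$.

For generic $\zeta$, the variety $Y=\gM^0_\zeta(v,w)$ is smooth, affine
and symplectic, and is diffeomorphic to $\gM_0(v,w)$ \cite{N1}. So
$\dim H^{2n}(Y)=m$. Restrict $\mathcal A$ to the line
$\{\zeta\}\times\mathbb A^1$ and complete it at $\hbar=0$. The result is
a formal quantization of $Y$. After inverting $\hbar$, its zeroth
Hochschild homology is $H^{2n}(Y)((\hbar))$ \cite{Br}, \cite{NT}. It
thus has $m$ linearly independent continuous traces. These remain
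independent on the dense subalgebra given by the restriction of
$\mathcal A$. Hence the restriction of $\mathcal H$ to the line has rank
at least $m$. Such lines cover a dense open subset of
$\operatorname{Spec}B$, so $\mathcal H$ has rank at least $m$.
\end{proof}

{\bf Remark.} Characters of nonisomorphic finite dimensional simple
modules are linearly independent. So Theorem \ref{t4} shows that
$A_\zeta$ has at most $\dim V_\lambda[\mu]$ such modules for every
$\zeta$. The exact number was found by other methods in \cite{BL}.

\end{document}
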